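\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[textheight=220mm,textwidth=150mm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}

\def\Br{{\rm Br}}
\def\Sha{{\rm Sha}}
\def\Gal{{\rm Gal}}
\def\Hom{{\rm Hom}}
\def\End{{\rm End}}
\def\Aut{{\rm Aut}}
\def\Tr{{\rm Tr}}
\def\H{{\rm H}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\A{{\mathbf A}}
\def\Ga{\Gamma}
\def\si{\sigma}
\def\eps{\varepsilon}
\def\hP{\widehat\Pi}

\title{Brauer--Manin obstruction and rational points\\ on Kummer varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $X$ be the Kummer variety of a 2-covering $Y$ of an abelian variety $A$ over a number field. We prove that if the Brauer--Manin set of $X$ is non-empty, then for every $n$ some quadratic twist of $Y$ is divisible by $2^n$ in the Tate--Shafarevich group. Now let $A$ be a product of pairwise non-isogenous abelian varieties with endomorphism ring $\Z$. Under a parity condition, which is necessary for this conclusion, we find a twist for which every factor has Selmer corank one and $Y$ is infinitely divisible. Finiteness of Tate--Shafarevich groups then implies that rational points are Zariski dense in $X$. No assumption is made on the Galois action on $A[2]$, on the reduction of $A$, or on the Brauer group of $X$.
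\end{abstract}

\section{Introduction}

The Brauer group of an abelian variety $A$ is most delicate at the prime 2. Orr, Skorobogatov, Valloni and Zarhin \cite{OSVZ} showed that its invariant subgroup, which Cao introduced to study local-to-global principles, is governed by the alternating forms on $A[2]$ induced by homomorphisms $A\to A^\vee$. On torsors under $A$, transcendental Brauer classes give no obstruction beyond the algebraic one \cite{Cre}. The arithmetic of the quotient by $[-1]$ is much less understood. There the 2-primary Brauer group decides whether the Brauer--Manin set is empty \cite{SZ}, and the main question is whether it also decides the existence of a rational point. For Kummer surfaces this is a case of Skorobogatov's conjecture on K3 surfaces \cite{Sko}.

Let $A$ be an abelian variety of dimension at least 2 over a number field $k$, and let $Y$ be the 2-covering given by a class $a\in\H^1(k,A[2])$. The Kummer variety $X$ is obtained by blowing up the fixed points of the antipodal involution of $Y$ and passing to the quotient. Let $U\subset X$ be the complement of the exceptional divisors. A point $x\in U(F)$ lifts to the twist $Y^\chi$ for a unique quadratic character $\chi=\chi_x$ of the field $F$.

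The known results use the descent-fibration method of Swinnerton-Dyer and the finiteness of Tate--Shafarevich groups. Skorobogatov and Swinnerton-Dyer \cite{SSD} and Harpaz \cite{Har} treat abelian varieties with rational 2-torsion; see also \cite{BM,BFM}. Harpaz and Skorobogatov \cite{HS} and Morgan \cite{Mor25} treat those with large Galois action on 2-torsion. The papers \cite{SSD,Har,HS,Mor25} also require special primes of bad reduction, and they go at most as far as the second descent. Among them, \cite{Har} brings in the algebraic Brauer--Manin obstruction. See \cite{CTS} for a recent account.

Our first result has no hypothesis on $A$. It says that the Brauer group of $X$, including its transcendental part, accounts for all the higher descents.

\begin{theo}\label{A}
Let $(x_v)\in X(\A_k)^{\Br}$, where $x_v\in U(k_v)$ for all $v$. For every finite set of places $S$ and every $n\geq1$ there is a quadratic character $\chi$ of $k$, equal to $\chi_{x_v}$ at each $v\in S$, such that $[Y^\chi]\in 2^n\,\Sha(A^\chi)$.
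\end{theo}

Now let $A=A_1\times\dots\times A_r$. We call $(x_v)$ {\em odd} if there is a finite set $S$ such that the $2^\infty$-Selmer corank of each $A_i^\chi$ is odd whenever $\chi$ equals $\chi_{x_v}$ at all $v\in S$. When the $A_i$ are principally polarised, it is enough to test a single $\chi$, because the parities depend only on the restrictions of $\chi$ to the archimedean, 2-adic and bad places \cite[Thm.~10.20]{Mor19}.

\begin{theo}\label{B}
Assume that the $A_i$ are pairwise non-isogenous over $k$ and that $\End_k(A_i)=\Z$. If $X(\A_k)^{\Br}$ contains an odd point, then there is a quadratic character $\chi$ such that each $A_i^\chi$ has $2^\infty$-Selmer corank one and $[Y^\chi]$ lies in the maximal divisible subgroup of $\Sha(A^\chi)$.

If, moreover, $\Sha[2^\infty]$ is finite for the quadratic twists of the $A_i$ of corank one, then $X(k)$ is Zariski dense in $X$.
\end{theo}

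Only endomorphisms defined over $k$ matter here. The parity condition is necessary for the existence of twists of corank one with the given local behaviour. Without it one would in general have to produce twists of rank two, and that case remains open. Sometimes the condition is automatic.

\begin{cor}\label{C}
Let $A$ be principally polarised, of odd dimension, with $\End_k(A)=\Z$. Suppose that $A(k_v)$ is connected for some real place $v$, and that $\Sha[2^\infty]$ is finite for the quadratic twists of $A$ of corank one. Then, for every $2$-covering of $A$, the Brauer--Manin obstruction is the only obstruction to the Hasse principle on $X$.
\end{cor}

The preprint \cite{OA} proves that $\Sha$ is finite for elliptic curves over $\Q$ of $2^\infty$-Selmer corank at most one. We use this only in the next statement.

\begin{cor}\label{D}
Let $f_1,f_2\in\Q[t]$ be separable quartics such that the Jacobians $E_i$ of $y^2=f_i(t)$ are not isogenous over $\Q$. Let $X$ be the K3 surface $z^2=f_1(t_1)f_2(t_2)$. Suppose that $E_1^d$ and $E_2^d$ have root number $-1$, and that some $(x_v)\in X(\A_\Q)^{\Br}$, with $x_v\in U(\Q_v)$, lifts to the twist $Y^d$ at $2$, $\infty$ and the bad primes of $E_1\times E_2$. Then $X(\Q)$ is Zariski dense in $X$.
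\end{cor}

In Section \ref{defi} we turn the Brauer--Manin condition into a lifting problem with nilpotent kernel. In Section \ref{pres} we use the Ne\v{s}et\v{r}il--R\"odl theorem to choose ramified primes for which the relations of the Galois group depend only on data that we prescribe by Chebotarev's theorem. In Section \ref{obs} we solve the lifting problem one central step at a time by varying these data. Most of each obstruction is removed by top-degree variations. What remains is dual to symmetric forms modulo alternating ones, and needs a separate argument (Lemma \ref{gadget}). Theorem \ref{A} is proved in Section \ref{div}. Theorem \ref{B} and its corollaries are proved in Section \ref{one}.

The principle that high-order differences of higher descents are governed by Frobenius elements is due to Smith \cite{Smi}, who uses it to determine distributions of Selmer groups under hypotheses on the Galois module. The exceptional behaviour of diagonal terms appears in the work of Koymans and Pagano \cite{KP}. Our variations are modelled on Milnor invariants of primes \cite{Mori} and on the calculus of trees for links \cite{CST}. For descent along ramified covers in general, see \cite{Dem}.

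\section{Definitions}\label{defi}

Let $n\geq3$. Let $\Sigma$ be a finite set of places containing the archimedean and 2-adic ones. Let $K/k$ be a finite Galois extension, unramified outside $\Sigma$ and containing $\mu_{2^{n+3}}$, and put $\Ga=\Gal(K/k)$. For finite $S\supset\Sigma$, let $G_S$ be the Galois group over $k$ of the maximal pro-2 extension of $K$ unramified outside $S$. This group is finitely generated. It has the same cohomology with finite 2-primary coefficients as the ring of $S$-integers, so Poitou--Tate duality and the localisation sequence apply to it \cite[Ch.~VIII, X]{NSW}.

If a group $H$ maps to $\Ga$, we write $H^\circ$ for the kernel. We write $G_F$ for the absolute Galois group of a field $F$, and $\kappa$ for the 2-adic cyclotomic character. A bar denotes reduction modulo 2. Generation is understood topologically.

\subsection{A nilpotent group}

Let $L$ be a free $\Z/2^n$-module of finite rank at least 2, with a surjective linear form $\eps$. Put
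$$W=\ker\eps,\qquad E=\eps^{-1}(1),\qquad V=\wedge^2\bar L,\qquad \iota(x\wedge y)=\eps(x)y-\eps(y)x.$$
The pairs $(u,\omega)\in L\times\wedge^2L$ with $\eps(u)\in\{0,1\}$ form a group under
$$(u,\omega)(u',\omega')=(u+su',\ \omega+\omega'+s\,u\wedge u'),\qquad s=(-1)^{\eps(u)}.$$
In the product of this group with $\F_2[\bar E]$, let $Q=Q_0$ be the subgroup generated by the involutions $[e]=(e,0,\bar e)$, $e\in E$. For $j\geq1$ let $Q_j\subset Q$ consist of the elements $(u,\omega,0)$ with $u$ and $\omega$ divisible by $2^j$. The elements of $Q$ with $u=0$ form a central subgroup $C$.

\begin{lem}\label{Q}
{\rm (i)} The group $Q$ acts on $E$ by $x\mapsto sx+2u$, and hence on $L$. The group $\Aut(L,\eps)$ acts on $Q$ by $[e]\mapsto[\varphi e]$. The resulting action of $Q$ on itself is conjugation.

{\rm (ii)} We have $Q/Q_1=\F_2[\bar E]$. For $1\leq j<n$ the map $\omega/2^j$ identifies $Q_j/Q_{j+1}$ with $V$, and then $u/2^j$ becomes $\iota$.

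{\rm (iii)} We have $[Q_i,Q_j]\subset Q_{i+j+1}$. For $e,e'\in\bar E$ and $v,v'\in V$ the graded brackets are
$[e,e']=e\wedge e'$, $[e,v]=e\wedge\iota v$ and $[v,v']=\iota v\wedge\iota v'$.
\end{lem}
{\em Proof.} Part (i) follows from $[e][e'][e]=[2e-e']$. Modulo 2 the pairs $(e,0)$ are commuting involutions, so $(\bar u,\bar\omega)$ is determined by the third coordinate. Induction on the length of a word gives $\iota\omega=(1-\eps(u))u$ on $Q$. Together with $[e+2^jz][e]=(2^jz,2^je\wedge z,0)$ for $z\in W$, this proves (ii). Part (iii) is a direct computation from the group law. $\Box$

\subsection{Lifting problems}

Suppose that $\Ga$ acts on $W$ and on $(\bar L,\eps)$, and that the two actions agree on $\bar W$. Define
$$\Pi=\{(g,\varphi)\in G_\Sigma\times\Aut(L,\eps)\ :\ \varphi=\pm g\text{ on }W,\ \ \varphi=g\text{ on }\bar L\}.$$
The sign is a character $\chi$ of $\Pi$. By Lemma \ref{Q} (i), $Q\to\Pi$ is a crossed module with cokernel $G_\Sigma$. Its kernel $N$ contains $Q_{n-1}$.

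A {\em cover} of $\Pi$ is an extension $\hP$ of $G_\Sigma$ by $Q$, with a compatible map $\hP\to\Pi$ through which $\hP$ acts on $Q$. In particular $\hP^\circ$ acts on $Q$ by inner automorphisms. A cover is an extension of $\Pi$ by $N$, whose class we denote by $\beta\in\H^2(\Pi,N)$. A {\em lifting problem} is a cover together with lifts $s_v\colon G_{k_v}\to\hP$ of $G_{k_v}\to G_\Sigma$, for $v\in\Sigma$.

\begin{lem}\label{cover}
{\rm (i)} If $G_{k_v}\to G_\Sigma$ lifts to $\Pi$ for all real $v$, then a cover exists. It can be changed so as to add any class of $\H^2(G_\Sigma,N)$ to $\beta$.

{\rm (ii)} Let $F$ be a complete discretely valued field and let $s\colon G_F\to\Pi$ be a homomorphism. Suppose that $s$ is unramified, or that $s(G_F)$ fixes some $e\in E$ and the image of inertia is generated by the image of $[e]$. Then $s^*\beta$ is inflated from the residue field.
\end{lem}
{\em Proof.} (i) The obstruction to the existence of a cover is the class of the crossed module in $\H^3(G_\Sigma,N)=\bigoplus_{v\ \rm real}\H^3(k_v,N)$, see \cite[Ch.~IV]{Bro}. A local lift kills its component at $v$. The second claim follows by taking Baer sums.

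(ii) The involution $[e]$ is central in the stabiliser of $e$ in $\hP$. So the restriction of $\beta$ to the stabiliser of $e$ in $\Pi$ is inflated from the quotient by $[e]$. $\Box$

\subsection{The Brauer--Manin condition}\label{BM}

Let $T$ be the 2-adic Tate module of $A$, and fix a cocycle representing $a$. Assume that $A$ has good reduction and $a$ is unramified outside $\Sigma$. Let $K$ be the smallest field over which $A[2^n]$, $\mu_{2^{n+3}}$ and the cocycle $a$ are trivial. Take $W=T/2^n$ and $L=\Z/2^n\oplus W$. Identify $E$ with $W$, and let $\Ga$ act on $\bar E$ by $x\mapsto gx+a(g)$.

A point $x\in U(F)$ lifts to $Y^{\chi_x}(F)$ and so gives a point of $A^{\chi_x}(F)$, well defined up to sign. Its Kummer class is represented by a $T$-valued cocycle $w\equiv a\bmod2$. The affine action $t\mapsto\chi_x(g)gt+w(g)$ on $T$ then defines $s_x\colon G_F\to\Pi$. All these homomorphisms come from a single homomorphism $\pi_1(U)\to\Pi$.

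\begin{prop}\label{brauer}
If $(x_v)\in X(\A_k)^{\Br}$, with all $x_v\in U(k_v)$, then there is a cover to which every $s_{x_v}$, $v\in\Sigma$, lifts.
\end{prop}
{\em Proof.} Take any cover. Each equivariant map $\lambda\colon N\to\mu_{2^\infty}$ gives a class $\lambda_*\beta$, and hence an element $\alpha_\lambda\in\Br(U)$.

Inertia at an exceptional divisor acts on $T$ through a reflection $t\mapsto2e-t$. The decomposition group fixes its unique fixed point $e$. By Lemma \ref{cover} (ii) and purity, $\alpha_\lambda\in\Br(X)$. For $v\notin\Sigma$, the inertia group of $k_v$ acts on $T$ via $x_v$ either trivially or through a reflection. The same lemma gives $\alpha_\lambda(x_v)=0$.

Therefore $(s_{x_v}^*\beta)_{v\in\Sigma}$ is orthogonal to all $\lambda$. By Poitou--Tate duality it comes from a class in $\H^2(G_\Sigma,N)$, which we subtract from $\beta$. $\Box$

\section{Presentations of Galois groups}\label{pres}

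\subsection{Relation modules}

Take the free profinite product of the groups $G_{k_v}$, $v\in\Sigma$, and of a free group of finite rank, with a homomorphism to $G_k$ that extends the inclusions of the $G_{k_v}$ and is surjective on $G_\Sigma$. For a finite set $x$, adjoin free generators $\tau_y$, $y\in x$, mapping to $1$ in $G_\Sigma$. Let $\Phi_x$ be the largest quotient over $\Ga$ such that $\Phi_x^\circ$ is pro-2. To {\em delete} $y$ means to put $\tau_y=1$.

Lift each $g\in\Ga$ to $\Phi_\emptyset$, with $1$ lifted to $1$, and write ${}^gw=gwg^{-1}$. A {\em letter} over $y$ is a pair $\eta=(g,y)$. We identify $y$ with $(1,y)$ and put $\tau_\eta={}^g\tau_y$, and similarly for other elements indexed by $y$. Then $\Phi^\circ_x$ is the free pro-2 product of $\Phi_\emptyset^\circ$ and the free group on the $\tau_\eta$.

Suppose now that $x$ is a set of primes outside $\Sigma$ which split completely in $K$. Send $\tau_y$ to an element of inertia at $y$ whose tame character is a fixed generator of $\Z_2(1)$. Then $\Phi_x\to G_{\Sigma\cup x}$ is surjective. Let $R_x$ be its kernel and put $\bar R_x=R_x/R_x^2[\Phi_x^\circ,R_x]$. Let $\si_y\in\Phi_x^\circ$ lift a Frobenius element, and put
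$$\rho_y=\si_y\tau_y\si_y^{-1}\tau_y^{-\kappa(\si_y)}\in R_x.$$
Let $r_\alpha\in R_x$ lift fixed generators of the finite module $\bar R_\emptyset$. We call the $r_\alpha$ and the $\rho_y$ the {\em relators}.

\begin{lem}\label{rel}
{\rm (i)} Let $x\subset z$ and let $M$ be a finite $2$-primary $G_{\Sigma\cup x}$-module. An equivariant homomorphism $R_z\to M$ factors through $R_x$ if and only if it kills $\rho_y$ for $y\in z\setminus x$. The analogous statement holds over $K$. In particular, the relators generate $R_x$ as a normal subgroup.

{\rm (ii)} The only linear relation among the $\rho_\eta$ in $\bar R_x$ is $\sum_\eta\rho_\eta=0$. Every equivariant $\delta\colon R_x\to\Z/4(1)$ satisfies $\sum_y\delta(\rho_y)=0$.

{\rm (iii)} If $x\neq\emptyset$, then $\bar R_x$ is a projective $\F_2[\Ga]$-module.

{\rm (iv)} Suppose that the $\si_\eta$ over a subset $x_0\subset x$ generate $G_\Sigma^\circ$. Then every homomorphism $\bar R_x\to\F_2$ killing all $\rho_\eta$ extends to a character of $\Phi_x^\circ$ which is trivial on the conjugates of the $G_{k_v}^\circ$ and on the $\tau_\eta$ not over $x_0$.
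\end{lem}
{\em Proof.} The group of equivariant homomorphisms $R_x\to M$ is the relative cohomology group $\H^2(G_{\Sigma\cup x},\Phi_x;M)$. To compute it we may replace $\Phi_x$ by the full free product, whose cohomology in degrees $i\geq2$ is $\bigoplus_{v\in\Sigma}\H^i(k_v,M)$.

(i) Such a homomorphism on $R_z$ is an extension of $G_{\Sigma\cup z}$ by $M$ together with a lift of $\Phi_z$. If it kills the $\rho_y$ in question, the extension splits at these primes. By the localisation sequence it is inflated from $G_{\Sigma\cup x}$, and each of these $\tau_y$ maps to a Frobenius-invariant element of $M(-1)$. After changing the extension of $G_{\Sigma\cup x}$ by the Gysin classes of these elements, the $\tau_y$ map to $1$. The converse is clear.

(ii) The value on $\rho_\eta$ (over $K$) or on $\rho_y$ (over $k$) is the local invariant of a class that is trivial at $\Sigma$. So this is the reciprocity sequence for the Brauer group.

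(iii) By Poitou--Tate duality, the map $\H^i(G_{\Sigma\cup x},M)\to\bigoplus_{v\in\Sigma}\H^i(k_v,M)$ is surjective for $i=2$, since $x\ne\emptyset$, and is bijective for $i=3$. So the relative $\H^3$ vanishes and $\Hom_\Ga(\bar R_x,-)$ is exact.

(iv) By (i) we have a central extension of $G_\Sigma^\circ$ by $\F_2$ with splittings at the places above $\Sigma$. We want a global splitting that induces these and is ramified, outside $\Sigma$, only over $x_0$. By Poitou--Tate duality, the obstruction is a linear form on the characters in $\H^1(G_\Sigma^\circ,\F_2)$ that kill the $\si_\eta$ over $x_0$. No non-zero character does so. $\Box$

\subsection{Configurations}

A {\em configuration} is a finite linearly ordered set $x$ of {\em vertices}, with an element $\theta_y\in\Phi^\circ_{\{y'<y\}}$ for each $y\in x$. The {\em type} of $y$ is the image of $\theta_y$ in $\Phi_\emptyset^\circ$. Every subset of $x$ becomes a configuration by deleting the other vertices.

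Order the subsets of $x$ by size, and then lexicographically. By induction, each $w\in\Phi_x^\circ$ is uniquely a product $\prod_{J\subset x}w_J$, where the {\em piece} $w_J\in\Phi_J^\circ$ is killed by deleting any one vertex of $J$. If $D\neq\emptyset$ has largest element $y$, the piece $(\theta_y)_{D\setminus y}$ is called the {\em mark} of $D$. A configuration is the same thing as an arbitrary family of marks.

We shall often use the following fact. {\em An element killed by deleting any one vertex of $J$ is a convergent product of iterated commutators, in the $\tau_\eta$ and in elements of $\Phi^\circ_\emptyset$, each of which involves every vertex of $J$.} Indeed, the deletions act on each quotient of the lower central series as commuting idempotents, and each such commutator is either fixed or killed by a given deletion.

A {\em realisation} of $x$ is a bijection between $x$ and a set of primes as above, together with a choice of the elements $r_\alpha$ and $\si_y$ for these primes.

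\begin{prop}\label{ramsey}
One can attach to every configuration $x$ elements $r_\alpha,\si_y\in\Phi_x^\circ$, depending only on its isomorphism class, with the following properties.

{\rm (a)} They are compatible with deletion of vertices.

{\rm (b)} Deleting $y$ and all later vertices from $\si_y$ gives $\theta_y$.

{\rm (c)} For every open normal subgroup of $\Phi_x$ there is a realisation whose elements $r_\alpha,\si_y$ agree with these modulo that subgroup.

{\rm (d)} In these realisations, $\bar R_x$ is the vector space with generators ${}^gr_\alpha$ and $\rho_\eta$, subject to $\sum\rho_\eta=0$ and to a fixed list of relations $\sum a_{g,\alpha}\,{}^gr_\alpha=\sum b_\eta\rho_\eta$. The coefficient $b_{(g,y)}$ depends only on $g$ and on the type of $y$.
\end{prop}
{\em Proof.} By compactness it suffices to treat the subsets of one configuration $x$, and to work modulo a fixed term of the lower 2-central series of $\Phi^\circ$. There are then finitely many possible marks on a set of given size.

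We use the theorem of Ne\v{s}et\v{r}il--R\"odl and Abramson--Harrington \cite{NR,AH}: finite linearly ordered sets whose subsets are labelled from given finite sets form a Ramsey class. Thus, for a given number of colours, there is a configuration $z$ with the following property. For every colouring of the subsets of $z$ of size at most $|x|$, some copy of $x$ in $z$ is such that the colour of each of its subsets depends only on the isomorphism class of that subset.

Choose primes for the vertices of $z$ in increasing order. By Chebotarev's theorem we can make the Frobenius at $y$ equal to $\theta_y$ in the relevant finite quotient of $G_{\Sigma\cup\{y'<y\}}$. Choose the $r_\alpha$ and $\si_y$ in $\Phi_z$. We can arrange (b), because the kernel of a deletion maps onto the kernel of the corresponding map of Galois groups. Fix a basis of the linear relations among the ${}^gr_\alpha$ in $\bar R_\emptyset$, and express each of them in $\bar R_z$ through the $\rho_\eta$.

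Colour $J\subset z$ by the images of the $r_\alpha$ and of the $\si_y$, $y\in J$, in our finite quotient of $\Phi_J$. If $J=\{y\}$, include the coefficients $b_{(g,y)}$ in the colour. The number of colours does not depend on $z$. A homogeneous copy of $x$ gives the result, with (d) following from Lemma \ref{rel} (i) and (ii). $\Box$

\medskip

From now on the relators of a configuration are formed from these elements. Realisations are always taken close enough for the finite quotients under consideration. By (d), the module $\bar R=\bar R_x$ and its generators are unaffected when we change marks of sets with at least two elements.

\subsection{Linearisation}

\begin{lem}\label{lin}
Let $D_1,\ldots,D_d$, $d\geq2$, be disjoint sets of vertices. Let $x$ and $x'$ be configurations on the same ordered set whose marks differ only on sets meeting every $D_i$. Write $w$ and $w'$ for corresponding relators. Let $\mathcal A$ be a $\Z_2$-algebra, free of finite rank, and let $F\colon\Phi_x\to\mathcal A^\times$ be a homomorphism with $F(\Phi_x^\circ)\subset1+2\mathcal A$. Let $m\in\{1,2\}$. Suppose that $F(w')\equiv1\bmod2^m$ for all relators, and that $F(\rho'_y)\equiv1\bmod 2^{m+1}$ for $y\in\bigcup D_i$.

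Then $w\mapsto2^{-d}(F(w)-F(w'))$ extends, for a suitable realisation, to a homomorphism $R_x\to\mathcal A/2^m$ that is equivariant for conjugation. One realisation of $x$ serves for any finite number of such data. The same holds over $K$, with $\Phi^\circ_x$ and the conjugates ${}^gw$ of the relators.
\end{lem}
{\em Proof.} Form a configuration $z\supset x$ by placing a copy next to each vertex of $\bigcup D_i$. For $t\in\{0,1\}^d$ let $x_t\subset z$ be obtained from $x$ by replacing $D_i$ with its copy whenever $t_i=1$. We can choose the marks so that $x_t\cong x'$ for all $t\ne0$. Several configurations $z$ can be glued along $x$ and realised together.

Delete the vertices outside $x_t$ and apply $F$. As $t$ varies, this gives a homomorphism $\tilde F$ from $\Phi_z$ to the units of the ring $\mathcal B=\mathcal A[2t_1,\ldots,2t_d]$ of functions on $\{0,1\}^d$. For a relator $w$ of $z$ not attached to a copy we have
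$$\tilde F(w)=1+(F(w')-1)\pi+(F(w)-F(w'))\prod_i(1-t_i),$$
where $\pi=1-t_i$ if $w=\rho_y$ with $y\in D_i$, and $\pi=1$ otherwise. For a copy of $y\in D_i$ we have $\pi=t_i$, and the last term is absent.

By assumption the middle term lies in $2^m\mathcal B$. Hence the last term lies in the ideal $2^d\prod(1-t_i)\mathcal A$ of $\mathcal B$. The image of this ideal in $\mathcal B/2^m$ has square zero and is isomorphic to $\mathcal A/2^m$, with $\mathcal B$ acting through evaluation at $t=0$. We obtain an equivariant homomorphism $R_z\to\mathcal A/2^m$. It factors through $R_x$ by Lemma \ref{rel} (i). $\Box$

\section{Removing the obstructions}\label{obs}

\subsection{Basic properties}

Fix a lifting problem and a configuration $x$. Consider homomorphisms $f\colon\Phi_x\to\hP$ over $G_\Sigma$ such that $f|G_{k_v}$ is $Q$-conjugate to $s_v$ for $v\in\Sigma$, and $\chi(f(\tau_y))=-1$ for all $y$. We call $f$ a {\em solution of level $j$} if it sends all relators into $Q_{j+1}$. A solution of level $n-2$ induces a homomorphism $G_{\Sigma\cup x}\to\Pi$ on a realisation.

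We have $f(\tau_\eta)\in[e_\eta]C$ for a unique $e_\eta\in E$, and we call $\bar e_\eta$ the {\em value} of $\eta$. Since $\hP^\circ$ centralises $C$,
\begin{equation}\label{rho}
f(\rho_\eta)=[f(\si_\eta)e_\eta]\,[e_\eta].
\end{equation}
In this section we assume that $x$ has an initial segment, its {\em core}, such that
\begin{equation}\label{star}
\text{the $\si_\eta$ over the core generate $G_\Sigma^\circ$, and the $\bar e_\eta$ over the core span $\bar L$.}
\end{equation}

A homomorphism $\delta\colon\bar R\to V$ is {\em admissible} if $\delta(\rho_\eta)=\bar e_\eta\wedge z_\eta$ for all $\eta$, where $z_\eta\in\bar W$. We call the $z_\eta=\iota\delta(\rho_\eta)$ its {\em longitudes}. By Lemma \ref{rel} (ii), the only constraint on them is $\sum\bar e_\eta\wedge z_\eta=0$.

Let $f$ have level $j-1$, where $1\leq j\leq n-2$. Its restriction to $R_x$ gives an equivariant homomorphism
$$o\colon\bar R\longrightarrow Q_j/Q_{j+1}=V.$$
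It is admissible by (\ref{rho}), and it vanishes if and only if $f$ has level $j$. We write $\Tr$ for the sum of all $\Ga$-translates.

\begin{lem}\label{trace}
{\rm (i)} We have $o=\Tr\,\delta$ for some admissible $\delta$.

{\rm (ii)} Let $\delta$ be admissible with zero longitudes. Then we can add $\Tr\,\delta$ to $o$ by changing $f$, without changing it modulo $Q_j$. If $\iota\delta=0$, then $f$ can also be kept unchanged modulo $C$.
\end{lem}
{\em Proof.} (i) The admissible homomorphisms form the kernel of
$$\Hom(\bar R,V)\longrightarrow\bigoplus_\eta V/(\bar e_\eta\wedge\bar W).$$
This map is surjective by Lemma \ref{rel} (ii), because the subspaces $\bar e_\eta\wedge\bar W$ span $V$. The source is cohomologically trivial by Lemma \ref{rel} (iii), and the target is induced. So the kernel is cohomologically trivial.

(ii) Extend $\delta$ to $\Phi_x^\circ$ by Lemma \ref{rel} (iv). Its corestriction is a cocycle $\Phi_x\to V$ which equals $\Tr\,\delta$ on $R_x$ and is a coboundary on each $G_{k_v}$. Twist $f$ modulo $Q_{j+1}$ by this cocycle. To do so, multiply the images of the free generators, and conjugate those of the $G_{k_v}$, by suitable elements of $Q_j$. If $\iota\delta=0$, we work in $\ker\iota=\wedge^2\bar W$ and take these elements in $C$. $\Box$

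\medskip

For admissible $\delta$ the tensor $\sum\bar e_\eta\otimes z_\eta$ is symmetric. So there is a unique $t(\delta)\in\bar W$ with
$$\ell(t(\delta))=\sum_\eta\ell(\bar e_\eta)\,\ell(z_\eta)\qquad\text{for all linear forms $\ell$ on $\bar L$.}$$
The map $t$ is equivariant, and it is surjective by (\ref{star}). If $o=\Tr\,\delta$, we denote the class of $t(\delta)$ in the coinvariants $\bar W_\Ga$ by $t_o$. Let $\ell$ be a linear form whose restriction to $\bar W$ is $\Ga$-invariant. Then
\begin{equation}\label{t}
\ell(t_o)=\sum_\eta\ell(\bar e_\eta)\,\gamma(\rho_\eta)\qquad\text{for any $\gamma\colon\bar R\to\F_2$ with $\Tr\,\gamma=\ell\iota o$.}
\end{equation}
Indeed, this holds for $\gamma=\ell\iota\delta$. By projectivity any other choice differs by a sum of terms $(g-1)\gamma'$. These contribute zero, because $\ell(g\bar e)-\ell(\bar e)$ is independent of $\bar e\in\bar E$ and $\sum\rho_\eta=0$. In particular, $t_o$ is well defined.

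\subsection{Trees}

\begin{lem}\label{tree}
Let $f$ have level $j-1$ and let $d=j+1$. Let $\eta_1,\ldots,\eta_d$ be letters over distinct vertices, forming a set $D$, and let $\bar e_1,\ldots,\bar e_d$ be their values. There is a change of the mark of $D$, independent of $f$, after which $f$ still has level $j-1$ and $o$ has changed by $\Tr\,\delta$. Here $\delta$ is admissible, and its only possibly non-zero longitudes are
$$\begin{array}{ll}
z_1=z_2=\bar e_1+\bar e_2 & (d=2),\\
z_1=\bar e_2+\bar e_3,\quad z_2=\bar e_1+\bar e_3,\quad z_3=\bar e_1+\bar e_2 & (d=3),\\
z_1=z_2=\bar e_{d-1}+\bar e_d,\quad z_{d-1}=z_d=\bar e_1+\bar e_2\qquad & (d\geq4).
\end{array}$$
\end{lem}
{\em Proof.} Any change of the mark of $D$ multiplies each conjugate of a relator by commutators that involve every vertex of $D$. Let $\mathbf y$ be a tuple of letters, one over each vertex of $D$. Let $\delta_{\mathbf y}$ be the component of this change in the multilinear part of the free Lie algebra over $\F_2$ on variables $X_\eta$, $\eta\in\mathbf y$.

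Then $\delta_{\mathbf y}$ is a homomorphism on $\bar R$. To see this, apply Lemma \ref{lin} over $K$ with $m=1$. For $\mathcal A$ take the free associative algebra on the $X_\eta$, modulo the monomials with a repeated variable. Let $F$ send $\tau_\eta$ to $1+2X_\eta$ for $\eta\in\mathbf y$, and kill the other free factors.

We have $\delta_{\mathbf y}(\rho_\eta)=0$ for $\eta\notin\mathbf y$. For $\eta\in\mathbf y$ we have $\delta_{\mathbf y}(\rho_\eta)=[X_\eta,\lambda_\eta]$, where $\lambda_\eta$ is the component of the change of $\si_\eta$ that is multilinear in the other variables. Lemma \ref{rel} (ii) gives $\sum[X_\eta,\lambda_\eta]=0$. A solution of this equation is determined by any one $\lambda_\eta$, because the Lie polynomials of degree one in $X_\eta$ form a free module over the associative algebra on the other variables. By the Jacobi identity, one solution for $\mathbf y=(\eta_1,\ldots,\eta_d)$ is
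$$\lambda_1=P'_2,\qquad \lambda_i=[P_{i-1},P'_{i+1}]\quad(1<i<d),\qquad\lambda_d=P_{d-1},$$
where $P_i=[\ldots[X_1,X_2],\ldots,X_i]$ and $P'_i=[X_i,\ldots,[X_{d-1},X_d]\ldots]$.

Let $y$ be the largest vertex of $D$. After translating by $\Ga$, we may assume that $y$ is one of the $\eta_i$. Multiply the mark of $D$ by the group commutator corresponding to that $\lambda_i$. By Proposition \ref{ramsey} (b), our tuple acquires the solution above, and every other tuple containing the letter $y$ acquires the zero solution.

Let $\delta$ be the sum of the $\delta_{\mathbf y}$ over the tuples containing $y$, evaluated at $X_\eta=\bar e_\eta$ by means of Lemma \ref{Q} (iii). Longer commutators map into $Q_{j+1}$, so $o$ changes by $\Tr\,\delta$. The same lemma gives the longitudes. $\Box$

\medskip

We call this change a {\em tree move}.

\begin{lem}\label{span}
Suppose that every element of $\bar E$ is the value of at least $d+2$ vertices of a subset $x_1\subset x$.

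{\rm (i)} Let $d\geq3$. Use only tree moves with at most one vertex outside $x_1$. Their longitudes span those of all admissible $\delta$ with $t(\delta)=0$.

{\rm (ii)} Let $d=2$ and $x_1=x$. Then the longitudes of tree moves span those of all admissible $\delta$.
\end{lem}
{\em Proof.} (i) A move with $\bar e_1=\bar e_2$ transfers an arbitrary longitude from $\eta_1$ to $\eta_2$. So it is enough to work in $\F_2[\bar E]\otimes\bar W$. Write $\langle e\rangle$ for the basis vectors of $\F_2[\bar E]$. The moves supply all elements
\begin{equation}\label{sym}
(\langle e\rangle+\langle e+z\rangle)\otimes z'+(\langle e\rangle+\langle e+z'\rangle)\otimes z.
\end{equation}
Modulo these, the first term is additive in $z$. The resulting parallelogram relations generate the kernel of $\F_2[\bar E]\to\bar L$. Hence the quotient is $\bar L\otimes\bar W$ modulo the tensors $z\otimes z'+z'\otimes z$. The kernel of its map to $V$ is spanned by the $z\otimes z$, and $t$ identifies this kernel with $\bar W$.

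(ii) Two moves with a common letter transfer a longitude. Three moves around a triangle give (\ref{sym}), and a single move gives $z\otimes z$. $\Box$

\subsection{Standard configurations}

We now add further vertices after the core. They provide room for our moves, while their values are forced by those of the core. The latter property will keep Selmer groups small.

The new vertices are called {\em satellites}. They have trivial type and are grouped into {\em units}. A unit consists of two consecutive vertices, its {\em stem} and its {\em tip}. It has an {\em address} $I$, which is a set of an odd number of letters over the core. We take the following units.
\begin{itemize}
\item For each address $I$, we take $2n$ {\em free} units.
\item For each pair of addresses $(I_0,I_1)$, we take $2n$ {\em gadgets}. A gadget consists of three {\em packets} $B_1,B_2,B_3$ and $n$ further units of address $I_0$. A packet consists of four consecutive units, with addresses $I_0,I_0,I_0,I_1$.
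\end{itemize}

For a vertex $y$ of trivial type, let $h(g)\in\F_2$ be the exponent of ${}^g\tau_y$ in $\si_y$. It does not depend on $y$. Let $y'<y$ both have trivial type. The exponents $h_1(g)$ of ${}^g\tau_{y'}$ in $\si_y$ can be prescribed by the mark of $\{y',y\}$. The exponents $h_2(g)$ of ${}^g\tau_y$ in $\si_{y'}$ then satisfy
$$h_2(g)+h(g)=h_1(g^{-1})+h(g^{-1}).$$
To prove this, take $y_1<y_2<y_3$ with this mark on each pair. Let $\xi$ be the character of $\Phi^\circ$ equal to $1\in\F_2$ on $\tau_{y_1}$ and $\tau_{y_2}$, and trivial on the other free factors. Define $\xi'$ similarly using ${}^g\tau_{y_2}$ and ${}^g\tau_{y_3}$. Both characters kill the relations, by Proposition \ref{ramsey} (a). The formula is Hilbert reciprocity for $\xi\cup\xi'$ over $K$.

On every pair of satellites from different units we put one fixed mark with $h_1=h$. On every unit we put one fixed mark for which $h_1$ differs from $h$ exactly at $g=1$. We use the marks between a stem and the core to insert the letters of its address. All other marks on sets containing a satellite are trivial. Then, modulo $\tau_y$ and the Frattini subgroup of $\Phi_x^\circ$,
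\begin{equation}\label{sat}
\si_y\equiv\nu\,\tau_{\rm tip}\prod_{\eta\in I}\tau_\eta\quad(y\text{ a stem}),\qquad\quad\si_y\equiv\nu\,\tau_{\rm stem}\quad(y\text{ a tip}),
\end{equation}
where $\nu$ is the product of $({}^g\tau_{y'})^{h(g)}$ over all $g\in\Ga$ and all satellites $y'$.

A configuration is {\em standard} if it is obtained from this one by changes of three kinds:
\begin{itemize}
\item changes of marks of pairs inside the core;
\item tree moves with $d\geq3$ and at most one vertex outside the free units;
\item {\em using} a gadget as in Lemma \ref{gadget} below, each gadget at most once.
\end{itemize}
Only the use of a gadget with $j=2$ affects (\ref{sat}). It multiplies $\si_y$, for each tip $y$ of a packet, by the generators at the eight tips of the other two packets.

\begin{lem}\label{forced}
Let $x$ be standard. Let $M$ be an $\F_2[\Ga]$-module with an invariant linear form $\eps$, and let $\phi\colon\Phi_x^\circ\to M$ be an equivariant homomorphism with $\eps\phi(\tau_y)=1$ for all $y$. The following conditions are equivalent:

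{\rm (i)} $\phi(\si_y)\in\F_2\,\phi(\tau_y)$ for all satellites $y$;

{\rm (ii)} $\phi(\tau_y)=\sum_{\eta\in I}\phi(\tau_\eta)$ for all satellites $y$, where $I$ is the address of $y$.
\end{lem}
{\em Proof.} We have $\eps\phi(\nu)=0$. So (i) for a stem says that $\phi(\tau_{\rm tip})=\phi(\nu)+\sum_I\phi(\tau_\eta)$. Given these equations, the tips of two packets of a gadget have total zero, and (i) for a tip says that $\phi(\tau_{\rm stem})=\sum_I\phi(\tau_\eta)$. The number of units is even, so the sum of $\phi(\tau_y)$ over all satellites is zero. Hence $\phi(\nu)=0$, which gives (ii). Conversely, (ii) implies $\phi(\nu)=0$ and then (i). $\Box$

\medskip

If $f$ is a solution, an element of $\Phi_x^\circ$ acts on $E$ by $e\mapsto\pm e+2u$. This defines a cocycle $u\colon\Phi_x^\circ\to L/2^{n-1}$ for the character $\chi$, and $\phi=\bar u$ is an equivariant homomorphism. By (\ref{rho}), condition (i) for $\phi$ says that $f(\rho_y)\in Q_2$ for all satellites. So at level at least 1 the value of a satellite is the sum of the values in its address. By (\ref{star}), every element of $\bar E$ arises in this way.

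\subsection{The diagonal invariant}

Tree moves with $d\geq3$ do not change $t_o$. We change it by moves of one degree lower, whose leading terms cancel.

\begin{lem}\label{gadget}
Let $x$ be standard, let $f$ have level $j-1$ with $2\leq j\leq n-2$, and let $z\in\bar W$. Take an unused gadget whose two addresses have values differing by $z$. We can change the marks of some $j$-element subsets of this gadget, and change $f$ without changing it modulo $Q_{j-1}$, so that $f$ again has level $j-1$ and $t_o$ has changed by the class of $z$.
\end{lem}
{\em Proof.} Put $d=j$, and choose tips $m_1,\ldots,m_{d-2}$ in the gadget outside the packets. For all $a<b$ and all tips $y\in B_a$, $y'\in B_b$, perform the tree move on $(y,m_1,\ldots,m_{d-2},y')$.

\smallskip

{\em Step 1: restoring the level.} Apply Lemma \ref{tree} to $f$, regarded as a solution of level $j-2$. Its obstruction was zero and becomes $\Tr\,\delta$, where $\delta$ is the sum over the 48 moves. A tip of a packet receives the longitude $z$ from each of the other two packets. The contributions at the $m_i$ occur in groups of four. So $\delta$ has zero longitudes.

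For one move, $\iota\delta({}^gr_\alpha)$ is a linear combination of values of letters. By Proposition \ref{ramsey} (a), its coefficients are the same for the 16 moves attached to $(a,b)$. Hence $\iota\delta=0$. By Lemma \ref{trace} (ii) we can restore level $j-1$ without changing the cocycle $u$. It remains to compute the change of $u(w)$ modulo $2^{d+1}$ for each relator $w$.

\smallskip

{\em Step 2: cancellation.} For any cocycle $u$ of $\Phi_x^\circ$ for the character $\chi$ we have
$$u(w)=u_0(w)+\sum_\eta\partial_\eta(w)\,u(\tau_\eta).$$
Here $u_0$ is the cocycle that agrees with $u$ on $\Phi_\emptyset^\circ$ and kills all $\tau_\eta$. The $\Z_2$-valued cocycle $\partial_\eta$ equals $1$ on $\tau_\eta$ and kills the other free factors. On a piece $w_J$ all these cocycles are divisible by $2^{|J|-1}$.

The pieces that change are those for which $J$ contains one of our 48 sets. They all enter $u(w)$ with the same sign, and only those with $|J|\leq d+1$ matter. Let $c(w,\eta)\in\Z/4$ be the change of $\partial_\eta(w)$, divided by $2^{d-1}$.

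Such a set $J$ has at most one vertex outside the gadget, and it cannot contain both a stem and a core vertex. So its isomorphism class is unchanged if we move the units in which it meets a given packet, preserving their order. There are 4 positions if $J$ meets one unit of the packet. There are 6 positions if it meets two, and then $|J|=d+1$. In both cases, equal contributions from all positions add up to zero modulo $2^{d+1}$. This proves (a) and (b) below.
\begin{itemize}
\item[(a)] The change of $u_0(w)$ is zero modulo $2^{d+1}$. We have $c(w,\eta)=0$ unless $w=\rho_y$, with $y$ in one packet and $\eta$ over another. In that case the pieces meeting the third packet contribute zero.
\item[(b)] The sum of $c(\rho_y,\eta)$ over the four positions of $y$ in its packet is zero. So is the sum over the four positions of $\eta$.
\item[(c)] The coefficient $c(\rho_y,(g,y'))$ is odd if and only if $g=1$ and $y,y'$ are tips of different packets.
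\end{itemize}
Statement (c) concerns only the multilinear terms, and is read off from the $\lambda_i$ in the proof of Lemma \ref{tree}.

For $a\neq b$, let $\Psi_{ab}\in\Z/4$ be the sum of $c(\rho_y,\eta)$ over all $y$ in the last unit of $B_a$ and all $\eta$ over the last unit of $B_b$. By (c), $\Psi_{ab}$ is odd.

\smallskip

{\em Step 3: the change of $t_o$.} By (a), the change of $\iota o$ kills the $r_\alpha$. It sends $\rho_y$ to the element $z_y\in\bar W$ defined by $2z_y=\sum_\eta c(\rho_y,\eta)e_\eta$ in $L/4$. By (b), the $z_y$ add up to zero over the stems of a packet, and also over its tips.

Let $\ell$ be as in (\ref{t}). All satellites have the same type, so by Proposition \ref{ramsey} (d) there is a homomorphism $\bar R\to\F_2$ that sends $\rho_y$ to $\ell(z_y)$ and kills the ${}^gr_\alpha$ and the ${}^g\rho_y$ with $g\neq1$. By (\ref{t}), $\ell(t_o)$ changes by
$$\sum_y\ell(\bar e_y)\ell(z_y)=\ell(z)\ell(z^*),$$
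where $z^*$ is the sum of the $z_y$ over the three last units.

By (c), the coefficient of each $e_\eta$ in $2z^*$ is even, so only $\bar e_\eta$ matters. By (b), we may replace $\bar e_{(g,y')}$ by $gz$ when $y'$ is in a last unit, and by $0$ otherwise. Therefore $2\ell(z^*)=\ell(z)\sum_{a\neq b}\Psi_{ab}$ in $\Z/4$. We must show that this sum equals $2$. As the $\Psi_{ab}$ are odd, it suffices to prove
\begin{equation}\label{rec}
\sum_{a<b}(\Psi_{ba}-\Psi_{ab})=0.
\end{equation}

{\em Step 4: reciprocity.} Let $x$ now denote the modified configuration. Fix $a<b$, and let $x'$ be obtained from $x$ by undoing the 16 moves attached to $(a,b)$. Let $p_a$ be the characteristic function of the last unit of $B_a$. Define $F\colon\Phi_x\to{\rm GL}_3(\Z_2)$ by $F={\rm diag}(\kappa,\chi,1)$ on $\Phi_\emptyset$ and
$$F(\tau_y)=\begin{pmatrix}1&2p_a(y)&0\\0&-1&2p_b(y)\\0&0&1\end{pmatrix}.$$
These matrices are involutions. Modulo 4, the $(1,2)$ and $(2,3)$ entries of $F$ are $2\psi_a$ and $2\psi_b$, where $\psi_a\colon\Phi_x\to\F_2$ is the character with $\psi_a(\tau_y)=p_a(y)$ that is trivial on $\Phi_\emptyset$. The character $\psi_a$ kills the relators, because a unit consists of two vertices of the same type. The $(1,3)$ entry is always divisible by 4. So $F\equiv1\bmod4$ on all relators.

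Write the $(1,2)$ and $(2,3)$ entries of $F(\si_y\tau_y\si_y^{-1})$ as $2(p_a(y)+\lambda_a)$ and $2(p_b(y)+\lambda_b)$. Then $\lambda_a$ and $\lambda_b$ are even. The entries of $F(\rho_y)$ in positions $(1,2)$, $(2,3)$ and $(1,3)$ are
\begin{equation}\label{entries}
-2\lambda_a,\qquad 2\lambda_b,\qquad 2\big(\lambda_ap_b(y)-\lambda_bp_a(y)-\lambda_a\lambda_b\big).
\end{equation}

For the sets $D_i$ of Lemma \ref{lin} take the tips of $B_a$, the tips of $B_b$, and the sets $\{m_i\}$. For $y$ in one of these sets, (\ref{sat}) shows that in $x'$ the image of $\si_y$ under $(\chi,\psi_a,\psi_b)$ lies in the group generated by the image of $\tau_y$. Thus 4 divides $\lambda_a$ and $\lambda_b$, and $F(\rho'_y)\equiv1\bmod8$. Lemma \ref{lin} with $m=2$ now gives an equivariant homomorphism from $R_x$ to the strictly upper triangular matrices over $\Z/4$. Let $\Omega_{ab}$ be its $(1,3)$ entry.

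Step 2 applies to the $(1,2)$ and $(2,3)$ entries, since $\kappa\equiv1\bmod2^{n+3}$ on $\Phi^\circ_x$. Modulo $2^{d+1}$, the number $\lambda_b$ changes only for $y\in B_a$. There it changes by $2^{d-1}\sum_\eta c(\rho_y,\eta)$, the sum being over the letters above the last unit of $B_b$. (Conjugation by $g\neq1$ introduces odd factors, which are irrelevant by (c).) The same holds with $a$ and $b$ exchanged. The product $\lambda_a\lambda_b$ does not change modulo $2^{d+1}$, because a change not divisible by $2^d$ occurs only at a tip, where the other factor is divisible by 4. So (\ref{entries}) gives
$$\sum_y\Omega_{ab}(\rho_y)=\Psi_{ba}-\Psi_{ab}.$$

By (c), the $(2,3)$ entry of our homomorphism reduces modulo 2 to the invariant character $\phi_a$ of $R_x$ which is $1$ on the $\rho_y$ for the tips of $B_a$ and $0$ on the other relators. Likewise, the $(1,2)$ entry reduces to $\phi_b$. Equivariance therefore reads
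$$\Omega_{ab}(grg^{-1})=\kappa(g)\Omega_{ab}(r)+2\psi_a(g)\phi_a(r)+2\psi_b(g)\phi_b(r).$$
In the sum over the three pairs $a<b$ the last two terms cancel. Hence $\sum\Omega_{ab}$ is an equivariant homomorphism $R_x\to\Z/4(1)$, and (\ref{rec}) follows from Lemma \ref{rel} (ii). $\Box$

\begin{prop}\label{step}
Let $x$ be standard, with fewer than $2n$ gadgets used. Let $f$ be a solution of level $j-1$ satisfying $(\ref{star})$, where $2\leq j\leq n-2$. By changing marks of sets with at least $j$ elements, and using at most one more gadget, we obtain a standard configuration with a solution of level $j$ that is congruent to $f$ modulo $Q_{j-1}$.
\end{prop}
{\em Proof.} By Lemma \ref{gadget} we may assume that $t_o=0$. Write $o=\Tr\,\delta$ with $\delta$ admissible. Since $t$ is surjective, we can add terms $(g-1)\delta'$ to $\delta$ so that $t(\delta)=0$. Lemmas \ref{tree} and \ref{span} (i), with $x_1$ the set of vertices of the free units, reduce us to the case when $\delta$ has zero longitudes. We conclude by Lemma \ref{trace} (ii). $\Box$

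\begin{rem}\label{passive}{\rm
We shall also use Proposition \ref{step} when further vertices $p$ follow the satellites, with $f(\tau_p)\in Q_1$ in place of $\chi(f(\tau_p))=-1$. The proof still applies, provided that $f(\rho_p)=1$ throughout. Indeed, $o$ then factors through the module $\bar R$ of the configuration without these vertices, and Lemma \ref{trace} (ii) does not alter $f(\tau_p)$. The pieces that contain some $p$ and are changed by a move on $d$ other vertices map into $Q_{d+1}$, so they play no part in Lemmas \ref{tree} and \ref{gadget}.}
\end{rem}

\section{Divisibility of twisted coverings}\label{div}

We return to the setting of Section \ref{BM}. Fix $(x_v)\in X(\A_k)^{\Br}$ and a set $\Sigma_0\supset S$ satisfying the conditions imposed there on $\Sigma$. For each $n$, Proposition \ref{brauer} gives a lifting problem over $\Sigma_0$.

\begin{prop}\label{first}
This problem extends to a set $\Sigma\supset\Sigma_0$ in such a way that $s_v$ has a fixed point in $E$ for $v\in\Sigma\setminus\Sigma_0$, and the following holds. There is a standard configuration, with fewer than $n$ gadgets used, and a solution of level $n-2$ satisfying $(\ref{star})$. The number of generators of $\Phi_{\rm core}$ is bounded independently of $n$.
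\end{prop}
{\em Proof.} The group $\hP/Q_1$ is an extension of $G_\Sigma$ by the self-dual module $M=\F_2[\bar E]$. Let $q_i\notin\Sigma$ be primes with Frobenius elements $\si_i$, and let $m_i\in M$ be fixed by $\si_i$. We look for a lift to $\hP/Q_1$ which is conjugate to $s_v$ on $\Sigma$, sends the generator of inertia at $q_i$ to $m_i$, and is unramified elsewhere. By Poitou--Tate duality there is a linear form $o_\Sigma$ on $\H^1(G_\Sigma,M)$ such that this lift exists if and only if
$$o_\Sigma(\xi)=\sum_i\langle\xi(\si_i),m_i\rangle\qquad\text{for all }\xi.$$

First take $\Sigma=\Sigma_0$. By Shapiro's lemma and Chebotarev's theorem, this condition can be met with one prime $q$ for each orbit in $\bar E$, and with $m_q$ a basis vector $\bar e_q$. Add these primes to $\Sigma$. Lift $\bar e_q$ to $e_q\in E$. Let $s_q$ send the generator of tame inertia $\tau_q$ to $[e_q]$, and send Frobenius to a lift that fixes $e_q$.

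Modulo $Q_1$, the global lift just found differs from $s_q$ by an unramified cocycle. So the new form $o_\Sigma$ is a sum of terms $\langle\xi(\tau_q),m'_q\rangle$ with $m'_q\in M$. As $\tau_q\in G_\Sigma^\circ$, we can write $o_\Sigma(\xi)=\sum\langle\xi(\gamma_i),\bar e_i\rangle$ with $\gamma_i\in G_\Sigma^\circ$, $\bar e_i\in\bar E$, and at most $|\bar E|^2$ terms.

Form a core from the following vertices, lifting their types to $\Phi_\emptyset^\circ$:
\begin{itemize}
\item for each $i$, one vertex of type $\gamma_i$ and value $\bar e_i$;
\item for each element of a set of normal generators of $G^\circ_\Sigma$ in $G_\Sigma$, two vertices of that type with equal values;
\item for each $\bar e\in\bar E$, four vertices of value $\bar e$ with equal types.
\end{itemize}
Then (\ref{star}) holds, and the criterion above gives a solution of level 0 on the core. Add the satellites, with values given by their addresses. Modulo $Q_1$ the contributions of a stem and its tip to each relator cancel, so we still have level 0.

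By Lemma \ref{forced}, the obstruction to level 1 kills the $\rho_y$ of the satellites. So it is a homomorphism on $\bar R_{\rm core}$. We remove it by applying Lemmas \ref{trace}, \ref{tree} and \ref{span} (ii) to the core. Proposition \ref{step} then takes us to level $n-2$.

For the last assertion we need only bound the number of normal generators of $G_\Sigma^\circ$. The group $G_{\Sigma_0}$ does not depend on $n$, and $|\Sigma\setminus\Sigma_0|\leq|\bar E|$. The fields $K$ lie in a fixed extension whose Galois group is a compact 2-adic Lie group. Such a group is finitely presented, and the number of generators of its closed subgroups is bounded. This gives the required bound. $\Box$

\medskip

\noindent{\em Proof of Theorem \ref{A}.} A realisation gives a homomorphism $G_k\to\Pi$. This amounts to a quadratic character $\chi$ and a cocycle $w$ with values in $A^\chi[2^n]$ such that $w\equiv a\bmod2$.

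At $v\in\Sigma_0$ we have $\chi=\chi_{x_v}$, and $w$ is the Kummer class of a local point. At the places of $\Sigma\setminus\Sigma_0$, and by (\ref{rho}) at the primes of the configuration, the decomposition group fixes a point of $E$. So $w$ is locally trivial there. Everywhere else $\chi$ and $w$ are unramified. Thus $w$ lies in the $2^n$-Selmer group, and $[Y^\chi]\in2^{n-1}\Sha(A^\chi)$. As $n$ is arbitrary, the theorem follows. $\Box$

\section{Twists of Selmer corank one}\label{one}

To prove Theorem \ref{B} we apply Proposition \ref{step} a second time, to a lifting problem built from the unwanted Selmer classes. We force these classes to ramify at auxiliary primes, and reciprocity then excludes them.

Let $\Sigma_0$ contain the set $S$ from the definition of an odd point. Let $T_i$ be the 2-adic Tate module of $A_i$, with the Weil pairing $\langle\ ,\ \rangle$ of some polarisation. By Faltings' theorems \cite{Fal}, the representations $T_i\otimes\Q$ are absolutely irreducible and pairwise non-isomorphic. Choose $c$ such that $2^c$ kills the cokernel of $\Z_2[G_k]\to\prod\End(T_i)$, and such that there are $t_i,t_i'\in T_i$ with $\langle t_i,t'_i\rangle\not\equiv0\bmod2^{c+1}$.

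\subsection{The Selmer matrix}

Take $x$ and $f$ from Proposition \ref{first}, with $n$ to be chosen below. Fix a realisation and a core vertex $y_0$. Let $\Lambda_i$ be the module of cocycles $w\colon\Phi_x\to T_i^\chi$ such that $w(\tau_{y_0})=0$ and such that, for each $v\in\Sigma$, the class of $w|G_{k_v}$ lies in the image of the 2-adic Kummer map. This is a free $\Z_2$-module of finite rank. It is saturated in the module of all cocycles, because the cokernel of the Kummer map is torsion-free.

Let $M_i$ be the linear map on $\Lambda_i$ given by evaluation on the relators of the realisation. At an odd prime every class with coefficients in $T_i^\chi$ is a Kummer class. So the elements of $\ker M_i$ give classes in $\varprojlim{\rm Sel}_{2^s}(A_i^\chi)$. Moreover, doubling defines a map
\begin{equation}\label{sel}
\ker(M_i\otimes\Q_2/\Z_2)\longrightarrow{\rm Sel}_{2^\infty}(A_i^\chi)
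\end{equation}
whose kernel and cokernel are killed by 4. Indeed, each $\tau_y$ acts as $-1$. Hence the local cohomology at $y$ is killed by 2, and the condition $w(\tau_{y_0})=0$ normalises a cocycle up to the coboundary of a 2-torsion point. In particular, $\ker M_i$ has odd rank.

Suppose that $M_iw\equiv0\bmod4$. Then $(\chi,\bar w)\colon\Phi_x^\circ\to\F_2\oplus A_i[2]$ satisfies Lemma \ref{forced} (i), so $\bar w$ is determined by its restriction to $\Phi_{\rm core}$. Consequently the total number of elementary divisors of the $M_i$ that are divisible by 4, zeros included, is at most a constant $D$ {\em independent of $n$}.

Fix $m_*\geq2c+3$, sufficiently large in terms of $A$, and take $n=5^{D+2}m_*$. For one of the numbers $m=5^sm_*$, $0\leq s\leq D$, no elementary divisor has valuation in $[m,5m)$. So we can write $\Lambda_i=\Lambda_i'\oplus\Lambda_i''$, where $M_i\equiv0\bmod2^{5m}$ on $\Lambda_i''$ and, for every $l\geq m$,
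\begin{equation}\label{gap}
M_iw\equiv0\bmod2^l\quad\Longrightarrow\quad w\in2^{l-m}\Lambda_i'+\Lambda_i''.
\end{equation}

The rank $d_i$ of $\Lambda''_i$ is odd. To see this, note that twice a polarisation comes from a rational divisor. Its Cassels--Tate pairing on $\Sha(A_i^\chi)[2^\infty]$ modulo divisible elements is therefore alternating \cite{PS}, and the exponent of its kernel is bounded independently of $\chi$. By (\ref{sel}), the finite valuations of the elementary divisors of $M_i$ thus occur in equal pairs, up to an error bounded in terms of $A$. For large $m_*$ no pair straddles the gap, so $d_i\equiv{\rm rk}\ker M_i\bmod2$.

The solution $f$ gives a cocycle modulo $2^n$ lifting $a$. Normalise it at $y_0$ by a coboundary, lift it to $\bigoplus\Lambda_i$, and apply (\ref{gap}). It follows that $\Lambda''_i$ has a basis $v_{i,1},\ldots,v_{i,d_i}$ such that
\begin{equation}\label{a}
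\text{the $i$-th component of $a$ is represented on $\Phi_x$ by $0$ or by $\bar v_{i,1}$.}
\end{equation}

The values of the joint cocycle $v^+=(v_{i,j})$ span a Galois submodule of $T^+=\bigoplus T_i^{d_i}$. Since the $v_{i,j}$ are linearly independent modulo 2, this submodule generates $T^+$ over $\prod\End(T_i)$. So it contains $2^cT^+$. We also have $v^+(g\tau_{y_0}g^{-1}\tau_{y_0})=2v^+(g)$. Let $H$ be the closed subgroup generated by the elements $g\tau_{y_0}g^{-1}\tau_{y_0}$. It acts trivially on the $T_i^\chi$, and
\begin{equation}\label{big}
v^+(H)\supset2^{c+1}T^+.
\end{equation}

\subsection{A second lifting problem}

If all $d_i$ equal 1, this subsection is omitted. Otherwise let $v=(v_{i,j})_{j\geq2}$, with values in $T'=\bigoplus T_i^{d_i-1}$. Let $\Phi_x$ act on $T'$ by $t\mapsto\chi(g)gt+2v(g)$. Each conjugate $\tau$ of a generator $\tau_y$ acts as the reflection with fixed point $v(\tau)$. Let $W'$ be the $\Z_2$-span of these points. One of them is $0$, so $W'$ is stable under the affine action. By the argument for (\ref{big}), it contains $2^{c+1}T'$.

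We apply Section \ref{defi} with $4m$ in place of $n$, with the same $\Sigma$ and $K$, and with the affine space $E'=W'/2^{4m}$. The relators act trivially on $W'/2^{4m+1}$. So the action on $E'$ factors through $G_{\Sigma\cup x}$, and $\si_\eta$ fixes the point $e_\eta=v(\tau_\eta)$ of $E'$. The linear part of $\si_\eta$ is $\pm1$, so $\si_\eta$ acts trivially or as $\tau_\eta$.

The $\si_\eta$ and $\tau_\eta$ generate $G^\circ_{\Sigma\cup x}$, by (\ref{star}). Hence this group acts trivially on $\bar E'$, and the $\bar e_\eta$ span $\bar E'$ affinely. We obtain a homomorphism $G_{\Sigma\cup x}\to\Pi'$. By Lemma \ref{forced} the values of the core already span, so (\ref{star}) holds for $E'$ too.

By Lemma \ref{cover} a cover of $\Pi'$ exists, and the obstruction to lifting our homomorphism to it vanishes at the primes of $x$. So the obstruction comes from $\H^2(G_\Sigma,N')$, and we remove it by changing the cover. Let $f'\colon\Phi_x\to\hP'$ be the resulting lift. Its restrictions to the $G_{k_v}$ define a lifting problem, and $f'$ kills all relators.

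For each $i$ and each pair $(j,j')=(2,3),(4,5),\ldots,(d_i-1,d_i)$, use (\ref{big}) to choose $g\in H$ with
$$v_{i,j}(g)=2^{c+1}t_i,\qquad v_{i,j'}(g)=2^{c+1}t'_i,$$
and with all other components of $v^+(g)$ equal to zero, including $v_{i,1}(g)$. For each such element append a vertex $p$ to $x$, with $\theta_p=g_p:=g$, and put
$$f'(\tau_p)=f'(g_p)^{2^{2m}}\in Q'_{2m}.$$
This is a solution of level $2m-1$ in the sense of Remark \ref{passive}.

We raise its level to $4m-2$ by Proposition \ref{step}. During this process $f'(\si_p)$ stays congruent to the original $f'(g_p)$ modulo $Q'_{2m-1}$. Therefore $f'(\rho_p)\in[Q'_{2m-1},Q'_{2m}]\subset Q'_{4m}=1$, as Remark \ref{passive} requires. Only marks of sets with at least $2m$ elements have been changed.

Realise the new configuration. The character $\chi$ of $\Phi_x$ now defines a new quadratic character of $k$, which is unramified at the primes $p$ and equal to $\chi_{x_v}$ on $\Sigma_0$. The translation part of the solution gives cocycles $b_{i,j}$ of $G_k$ with values in $A_i^\chi[2^{4m}]$, for $j\geq2$. As in the proof of Theorem \ref{A}, they satisfy the Selmer conditions away from the primes $p$. At these primes,
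$$b_{i,j}(\tau_p)=2^{2m+1}v_{i,j}(g_p).$$

\subsection{End of the proofs}

{\em Proof of Theorem \ref{B}.} Let $M_i^{\rm new}$ be the map on $\Lambda_i$ attached to the new realisation, with the vertices $p$ deleted. The relators have changed by commutators of length at least $2m$, so $M_i^{\rm new}\equiv M_i\bmod2^{2m-1}$. The kernel of $M_i^{\rm new}$ has odd rank, because $(x_v)$ is odd. Let $w$ belong to this kernel. By (\ref{gap}),
$$w\equiv\sum_jc_jv_{i,j}\bmod2^{m-1},\qquad c_j\in\Z_2.$$

Let $p$ be the prime attached to $i$ and $(j,j')$. In the reciprocity law for $b_{i,j}\cup w$ only the term at $p$ can be non-zero. Hence
$$2^{2m+c+2}\langle t_i,w(g_p)\rangle\equiv0\bmod2^{4m}.$$
We have $w(g_p)\equiv2^{c+1}(c_jt_i+c_{j'}t_i')\bmod2^{m-1}$ and $m\geq2c+3$. It follows that $c_{j'}$ is even. Using $b_{i,j'}$ we find in the same way that $c_j$ is even.

Thus the saturated, non-zero submodule $\ker M_i^{\rm new}$ reduces modulo 2 to the line spanned by $\bar v_{i,1}$. So it has rank one, and $A_i^\chi$ has corank one by (\ref{sel}). The cocycle $a$ is inflated from $G_\Sigma$, so (\ref{a}) remains valid for the new realisation. Hence $a$ lifts to $\varprojlim{\rm Sel}_{2^s}(A^\chi)$, which implies that $[Y^\chi]$ lies in the maximal divisible subgroup of $\Sha(A^\chi)$.

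If the groups $\Sha(A_i^\chi)[2^\infty]$ are finite, then $Y^\chi\cong A^\chi$ and each $A_i^\chi$ has rank one. The $A_i^\chi$ are simple over $k$, so their rational points are Zariski dense. Finally, $Y^\chi$ dominates $X$. $\Box$

\medskip

\noindent{\em Proof of Corollary \ref{C}.} The group $\Br(X)$ is finite modulo constants \cite{SZ}. So a non-empty Brauer--Manin set contains a point with all components in $U$. Let $v$ be the given real place. As $A(k_v)$ is connected, we have $\H^1(k_v,A[2])=0$. Hence both twists of $Y$ over $k_v$ have connected real locus and contain a real fixed point of the involution. It follows that $X(k_v)$ is connected. We can therefore give $\chi_{x_v}$ either value without leaving the Brauer--Manin set. In the parity formula of \cite[Thm.~10.20]{Mor19} the factor at a real place is $\chi_v(-1)^{\dim A}$, so one of the two choices is odd. Now apply Theorem \ref{B}. $\Box$

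\medskip

\noindent{\em Proof of Corollary \ref{D}.} For an elliptic curve over $\Q$, the root number gives the parity of the $2^\infty$-Selmer corank \cite{Mon}. So $(x_v)$ is odd. We have $\End_\Q(E_i)=\Z$, and the finiteness needed in Theorem \ref{B} is provided by \cite{OA}. $\Box$

{\small
\begin{thebibliography}{OSVZ22}

\bibitem[AH78]{AH} F.G. Abramson and L.A. Harrington. Models without indiscernibles. {\em J. Symbolic Logic} {\bf 43} (1978) 572--600.

\bibitem[BFM]{BFM} A. Bartel, S. Frengley and A. Morgan. On 2-Selmer distributions for abelian varieties with extra endomorphisms. \texttt{arXiv:2612.02246}

\bibitem[BM]{BM} A. Bartel and A. Morgan. Hasse principle in twist families and distributions of 2-Selmer groups. \texttt{arXiv:2508.14026}

\bibitem[Bro82]{Bro} K.S. Brown. {\em Cohomology of groups}. Springer-Verlag, 1982.

\bibitem[CTS]{CTS} J.-L. Colliot-Th\'el\`ene and A.N. Skorobogatov. Hasse principles from BSD for small Selmer corank. \texttt{arXiv:2612.02859}

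\bibitem[CST12]{CST} J. Conant, R. Schneiderman and P. Teichner. Whitney tower concordance of classical links. {\em Geom. Topol.} {\bf 16} (2012) 1419--1479.

\bibitem[Cre]{Cre} B. Creutz. No transcendental Brauer--Manin obstructions on abelian varieties. \texttt{arXiv:1711.01541}

\bibitem[Dem]{Dem} J.L. Demeio. Ramified descent. \texttt{arXiv:2112.00843}

\bibitem[Fal83]{Fal} G. Faltings. Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern. {\em Invent. math.} {\bf 73} (1983) 349--366.

\bibitem[Har19]{Har} Y. Harpaz. Second descent and rational points on Kummer varieties. {\em Proc. London Math. Soc.} {\bf 118} (2019) 606--648.

\bibitem[HS16]{HS} Y. Harpaz and A.N. Skorobogatov. Hasse principle for Kummer varieties. {\em Algebra Number Theory} {\bf 10} (2016) 813--841.

\bibitem[KP]{KP} P. Koymans and C. Pagano. On Stevenhagen's conjecture. \texttt{arXiv:2201.13424}

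\bibitem[Mon96]{Mon} P. Monsky. Generalizing the Birch--Stephens theorem. I. Modular curves. {\em Math. Z.} {\bf 221} (1996) 415--420.

\bibitem[Mor19]{Mor19} A. Morgan. Quadratic twists of abelian varieties and disparity in Selmer ranks. {\em Algebra Number Theory} {\bf 13} (2019) 839--899.

\bibitem[Mor]{Mor25} A. Morgan. Hasse principle for Kummer varieties in the case of generic 2-torsion. \texttt{arXiv:2309.02374}

\bibitem[Mori12]{Mori} M. Morishita. {\em Knots and primes}. Springer, 2012.

\bibitem[NR77]{NR} J. Ne\v{s}et\v{r}il and V. R\"odl. Partitions of finite relational and set systems. {\em J. Combin. Theory Ser. A} {\bf 22} (1977) 289--312.

\bibitem[NSW08]{NSW} J. Neukirch, A. Schmidt and K. Wingberg. {\em Cohomology of number fields}. 2nd ed., Springer, 2008.

\bibitem[OA]{OA} OpenAI. The two-primary Birch--Swinnerton-Dyer formula in Selmer corank at most one. Preprint, 2026, \texttt{github.com/openai/math}

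\bibitem[OSVZ]{OSVZ} M. Orr, A.N. Skorobogatov, D. Valloni and Yu.G. Zarhin. Invariant Brauer group of an abelian variety. \texttt{arXiv:2007.05473}

\bibitem[PS99]{PS} B. Poonen and M. Stoll. The Cassels--Tate pairing on polarized abelian varieties. {\em Ann. of Math.} {\bf 150} (1999) 1109--1149.

\bibitem[Sko09]{Sko} A.N. Skorobogatov. Diagonal quartic surfaces. In {\em Explicit methods in number theory}, Oberwolfach Reports, 2009.

\bibitem[SSD05]{SSD} A.N. Skorobogatov and P. Swinnerton-Dyer. 2-descent on elliptic curves and rational points on certain Kummer surfaces. {\em Adv. Math.} {\bf 198} (2005) 448--483.

\bibitem[SZ17]{SZ} A.N. Skorobogatov and Yu.G. Zarhin. Kummer varieties and their Brauer groups. {\em Pure Appl. Math. Q.} {\bf 13} (2017) 337--368.

\bibitem[Smi]{Smi} A. Smith. The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families, I and II. \texttt{arXiv:2207.05674}, \texttt{arXiv:2207.05143}

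\end{thebibliography}}
\end{document}
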